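\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{step}{Step}
\newtheorem{stepb}{Step}
\numberwithin{equation}{section}

\newcommand{\B}{\mathfrak B}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ot}{\otimes}
\newcommand{\tH}{\widetilde H}
\newcommand{\gdim}{\operatorname{GKdim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\YD}[1]{{}^{#1}_{#1}\mathcal{YD}}

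\begin{document}

\title[Finite GKdim and finite Weyl groupoids]{Finite GK-dimensional Nichols algebras over arbitrary Hopf algebras and finite Weyl groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a tuple of finite-dimensional irreducible Yetter--Drinfeld modules over a Hopf algebra with bijective antipode, in any characteristic. We show that if the Nichols algebra $\B(M)$ has finite Gelfand--Kirillov dimension, then $M$ admits all reflections and its Weyl groupoid is finite.

For diagonal braidings in characteristic zero this was conjectured by Andruskiewitsch, Angiono and Heckenberger and proved by Angiono and Garc\'ia Iglesias. Our proof uses no classification and no computer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\Bbbk$ is an algebraically closed field of arbitrary characteristic and $H$ is a Hopf algebra over $\Bbbk$ with bijective antipode.

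To classify Hopf algebras of finite Gelfand--Kirillov dimension ($\gdim$) by the Lifting Method, one must first decide which Nichols algebras have finite $\gdim$. For braidings of diagonal type the relevant invariant is the root system of \cite{H1}, and the finite ones are listed in \cite{H2} when $\operatorname{char}\Bbbk=0$. The link with growth was proposed in \cite{AAH1}.

\begin{conjecture}\label{conj}
A Nichols algebra of diagonal type with finite $\gdim$ has a finite root system.
\end{conjecture}

In characteristic zero this was proved for rank $2$ in \cite{AAH2}, for rank $3$ and for Cartan type in \cite{AG1}, and in general in \cite{AG2}. The last proof goes through the list of \cite{H2} rank by rank, with computer calculations in ranks $4$ to $7$. The analogue for Noetherian Nichols algebras of diagonal type is in \cite{AHV}.

Root systems exist far beyond the diagonal case. Reflections and Weyl groupoids are available for tuples $M=(M_1,\dots,M_\theta)$ of finite-dimensional irreducible Yetter--Drinfeld modules over any $H$ \cite{AHS,HS2}. Once the Weyl groupoid is known to be finite, much more is known. The Nichols algebra $\B(M)=\B(M_1\oplus\dots\oplus M_\theta)$ factorizes over the positive roots \cite{HS2}, the possible root systems are classified \cite{CH}, and over non-abelian groups so are the tuples themselves \cite{HV1,HV2}. To apply these results to growth one needs Conjecture \ref{conj} for general tuples; see \cite{A} for the case of groups. This is our main result.

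\begin{theorem}\label{thm:main}
Let $M$ be a tuple of finite-dimensional irreducible objects of $\YD{H}$. Then $\gdim\B(M)<\infty$ if and only if the following hold:
\begin{enumerate}[label=\rm(\roman*)]
\item $M$ admits all reflections and has finitely many real roots;
\item $\gdim\B(M_\beta)<\infty$ for the irreducible module $M_\beta$ attached to each positive real root $\beta$.
\end{enumerate}
\end{theorem}

The sufficiency of (i) and (ii) is known, see (R3) below, and so is the necessity of (ii) once (i) holds. What we prove is the necessity of (i). The theorem reduces the question of finite $\gdim$ for semisimple modules to the irreducible case; about that case it says nothing.

Allowing every $H$ is what makes an induction on the rank possible. Splitting off $\B(M_i)$ leaves a tuple of rank $\theta-1$ over the Hopf algebra $\B(M_i)\#H$, as in \cite{CL}. With this, all ranks follow in a few lines from rank $2$ (Section \ref{sec:higher}). The difficulty is therefore rank $2$ over an arbitrary $H$, where there is no list to consult.

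In rank $2$ the real roots alone do not suffice. There may be only $O(\log n)$ of them up to height $n$, which is compatible with polynomial growth. We need further roots. For a Kac--Moody algebra these come from the rule that two non-orthogonal real roots have a root as their sum or difference. Proposition \ref{prop:criterion} is a quantitative substitute for this rule, obtained from Shapovalov maps. We then apply it to many pairs of real roots, chosen through the continued fraction of their limit slope, and obtain more roots than polynomial growth allows.

The tools have earlier sources. Lemma \ref{lem:positive} uses the coideal subalgebras of \cite{AAH2,AG1}, and Lemma \ref{lem:reflections} extends a lemma of Rosso \cite{R}. The determinant in Proposition \ref{prop:det} is computed by the method of \cite{KK}; see \cite{HY} for diagonal type and \cite{W} for induced modules and reflections over general $H$. Comparing a Verma module with its parabolic subquotients goes back to \cite{J}.

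\section{Preliminaries}

Let $\Lambda=\Z^\theta$, with basis $\alpha_1,\dots,\alpha_\theta$, and let $\hgt\colon\Lambda\to\Z$ be the sum of the coordinates. The Hilbert series of a $\Lambda$-graded space $N$ is $\ch N=\sum_\lambda \dim N_\lambda\, t^\lambda$. Inequalities between series are coefficientwise. We write $c^2_{X,Y}=c_{Y,X}c_{X,Y}$, and say that $X$ \emph{centralizes} $Y$ if $c^2_{X,Y}=\id$. As $\B(M)$ is generated by its finite-dimensional component of degree one, $\gdim\B(M)<\infty$ means that $\dim\B^n(M)$ is bounded by a polynomial in $n$.

\subsection{Nichols algebras and reflections}

To keep track of degrees we work over $\tH=H\ot\Bbbk\Lambda$. We place $M_i$ in degree $\alpha_i$ and let $\Lambda$ act trivially on it; this does not change the braiding. Set $R=\Bbbk\Lambda$, with basis $(z^\lambda)_{\lambda\in\Lambda}$. Every Yetter--Drinfeld module over $\tH$, or over one of the bosonizations below, is a $\Lambda$-graded $R$-module, and morphisms are graded and $R$-linear.

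Fix $i$. For $j\ne i$ let $L_j^n=(\ad_c M_i)^n(M_j)\subseteq\B(M)$ and $L_j=\bigoplus_n L_j^n$. Note that $L_j^1=0$ if and only if $M_i$ centralizes $M_j$. We use the following results from \cite{AHS,HS1} and \cite[Chapters 12--14]{HS2}.

\begin{enumerate}[leftmargin=*,label=\rm(R\arabic*)]
\item The $L_j$ are irreducible Yetter--Drinfeld modules over $\B(M_i)\#\tH$, and also over $\B(M_i)\#H$. Moreover $\B(M)\simeq K\#\B(M_i)$, where $K=\B(\bigoplus_{j\neq i}L_j)$.

\item Assume that all $L_j$ are finite-dimensional. The \emph{reflection} $R_iM$ has $M_i^*$ in position $i$ and the top component of $L_j$ in position $j$. Its entries are irreducible and their degrees form a basis of $\Lambda$.

There is a braided monoidal equivalence $\Omega$ from rational Yetter--Drinfeld modules over $\B(M_i)\#\tH$ to those over $\B(M_i^*)\#\tH$. (Rational means that each vector is killed by all elements of large degree.) It does not change the underlying objects and morphisms of $\YD{\tH}$, and $\B(M_i^*)$ acts on $\Omega(N)$ through the duality pairing and the coaction of $\B(M_i)$. Finally, $\B(R_iM)\simeq\Omega(K)\#\B(M_i^*)$.

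\item We say that $M$ \emph{admits all reflections} if they can be iterated at will. The \emph{real roots} are then the degrees $\beta$ of the entries $M_\beta$ of the iterated reflections. If there are finitely many, the Weyl groupoid is called \emph{finite}, and $\B(M)\simeq\bigotimes_{\beta>0}\B(M_\beta)$ as graded vector spaces.
\end{enumerate}

\subsection{Root systems}

The series $h_M=\ch\B(M)$ has a unique factorization
\[
h_M=\prod_\alpha h_\alpha(t^\alpha),\qquad h_\alpha(s)\in1+s\Z[[s]],
\]
where $\alpha$ runs over the indivisible vectors of $\N_0^\theta$.

\begin{lemma}\label{lem:positive}
The coefficients of each $h_\alpha$ are non-negative.
\end{lemma}

\begin{proof}
Set $B=\B(M)$. We recall the following from \cite[\S6.3]{HS2}. Let $E\subseteq B$ be a graded left coideal subalgebra in $\YD{\tH}$ and let $\pi\colon B\to\bar B=B/E^+B$ be the projection. Then $E=B^{\operatorname{co}\bar B}$, and $B\simeq E\ot\bar B$ as graded left $E$-modules and right $\bar B$-comodules.

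Choose an additive map $f\colon\Lambda\to\mathbb R$ with kernel $\Z\alpha$. Let $\Gamma\subseteq\N_0^\theta$ be either $\{f\ge0\}$ or $\{f>0\}\cup\{0\}$. Both $\Gamma$ and its complement in $\N_0^\theta$ are closed under addition. Put $B_\Gamma=\bigoplus_{\lambda\in\Gamma}B_\lambda$ and
\[
E_\Gamma=\{x\in B:\Delta(x)\in B\ot B_\Gamma\}.
\]
This is a graded left coideal subalgebra contained in $B_\Gamma$.

We claim that $\bar B=B/E_\Gamma^+B$ vanishes in all degrees in $\Gamma\setminus\{0\}$. Otherwise take $y\neq0$ of such a degree and of minimal height. Then $y$ is primitive, because the complement of $\Gamma$ is closed under addition. Hence there is $x\in B$, of the same degree, with $(\id\ot\pi)\Delta(x)=x\ot1+1\ot y$. By coassociativity $\Delta(x)-1\ot x\in B\ot E_\Gamma$. So $x\in E_\Gamma^+$ and $y=\pi(x)=0$, a contradiction.

It follows that $\ch E_\Gamma=\prod_{\alpha'\in\Gamma}h_{\alpha'}(t^{\alpha'})$. Let $E\subseteq E'$ correspond to the two choices of $\Gamma$, so that $h_\alpha(t^\alpha)=\ch E'/\ch E$. As a graded left $E$-module, $E'$ is a direct summand of the free module $B$. Hence it is free, and the lemma follows.
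\end{proof}

Set $h_{-\alpha}=h_\alpha$, and $h_\alpha=1$ for indivisible $\alpha\notin\pm\N_0^\theta$. Define
\[
\varDelta=\{\alpha:h_\alpha\ne1\},\qquad \mu_\alpha(s)=s\,h_\alpha'(s)/h_\alpha(s).
\]
We call the elements of $\varDelta$ \emph{root directions}. By Lemma \ref{lem:positive}, $\mu_\alpha$ is non-negative and non-decreasing on the positive reals where $h_\alpha$ converges. By (R1) and (R2),
\begin{equation}\label{eq:hrefl}
h_M=\ch K\cdot h_{\alpha_i}(t^{\alpha_i}),\qquad h_{R_iM}=\ch K\cdot h_{\alpha_i}(t^{-\alpha_i}).
\end{equation}
Thus $M$ and its reflections have the same family $(h_\alpha)$. In particular every real root $\beta$ lies in $\varDelta$, and $h_\beta$ is the Hilbert series of $\B(M_\beta)$.

\begin{lemma}\label{lem:reflections}
If $\gdim\B(M)<\infty$, then $M$ admits all reflections, and their Nichols algebras have finite $\gdim$.
\end{lemma}

\begin{proof}
Suppose that $L=L_j$ is infinite-dimensional, so that $L^n\neq0$ for all $n$. Its braiding maps $L^a\ot L^b$ into $\bigoplus_{s\ge0}L^{b+s}\ot L^{a-s}$. Apply the quantum symmetrizer to $L^{n_1}\ot\dots\ot L^{n_r}$, where $n_1<\dots<n_r$. In each of its summands, degree passes only from a strand to strands that start further to the right.

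So a component of the image indexed by an increasing sequence $(n'_s)$ satisfies $n_1'+\dots+n_s'\le n_1+\dots+n_s$ for all $s$. The component with $n'=n$ comes from the identity permutation alone. By triangularity, the sum of all these subspaces embeds in $\B(L)\subseteq\B(M)$. Hence $\B(M)$ grows at least like the number of partitions into distinct parts, a contradiction.

Thus $R_iM$ is defined. As $K$ is finitely generated, the heights for $M$ and for $R_iM$ are comparable on its support. So $\gdim\B(R_iM)<\infty$ by \eqref{eq:hrefl}, and we iterate.
\end{proof}

\section{Shapovalov maps}

\subsection{Induced and coinduced modules}

Let $A$ be a Hopf algebra with bijective antipode, let $B$ be a connected graded Hopf algebra in $\YD{A}$, and let $\pi\colon B\#A\to A$ be the projection. For $N\in\YD{A}$ we have two Yetter--Drinfeld modules over $B\#A$:
\begin{itemize}[leftmargin=*]
\item $\Ind_BN=(B\#A)\ot_AN$, with the regular action and the coaction
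\[a\ot n\mapsto a_{(1)}n_{(-1)}S(a_{(3)})\ot(a_{(2)}\ot n_{(0)});\]
\item $\Coind_BN=(B\#A)\,\square_AN$, with the regular coaction and the action
\[a\cdot(b\ot n)=a_{(1)}bS(a_{(3)})\ot\pi(a_{(2)})n.\]
\end{itemize}
Both are isomorphic to $B\ot N$ in $\YD{A}$. Let $P$ be a Yetter--Drinfeld module over $B\#A$. An $A$-linear and $B\#A$-colinear map $N\to P$ extends uniquely to a morphism $\Ind_BN\to P$. Dually, a $B\#A$-linear and $A$-colinear map $P\to N$ lifts uniquely to a morphism $P\to\Coind_BN$.

The \emph{Shapovalov map} is the morphism $\Sh^B_N\colon\Ind_BN\to\Coind_BN$ that is the identity on $N$. It sends $a\ot n$ to $a_{(1)}n_{(-1)}S(a_{(3)})\ot\pi(a_{(2)})n_{(0)}$. In terms of the coproduct $b\mapsto b^{(1)}\ot b^{(2)}$ and the antipode of $B$, this reads
\begin{equation}\label{eq:Sh}
\Sh_N^B(b\ot n)=(b^{(1)}\ot 1)\; c^2_{B,N}\big(S_B(b^{(2)})\ot n\big).
\end{equation}
So it is natural in $N$ and is preserved by braided monoidal equivalences.

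Let $B=K\#B_1$. Then $\Ind_B=\Ind_K\Ind_{B_1}$ and $\Coind_B=\Coind_K\Coind_{B_1}$. By uniqueness,
\begin{equation}\label{eq:trans}
\Sh^B_N=\Sh^K_{\Coind_{B_1}N}\circ(\id_K\ot\Sh^{B_1}_N)
=(\id_K\ot\Sh^{B_1}_N)\circ\Sh^K_{\Ind_{B_1}N}.
\end{equation}

Now let $X\in\YD{H}$ be finite-dimensional and $\Lambda$-graded. Then $X_R=X\ot R$ is in $\YD{\tH}$, with $\Lambda$ acting by multiplication on $R$. We write $\Sh^M_X=\Sh^{\B(M)}_{X_R}$. In each degree it is a square matrix over $R$, given by \eqref{eq:Sh} computed over $H$ with the extra factor $z^{\deg b^{(2)}}$.

\subsection{The determinant}

\begin{proposition}\label{prop:det}
The determinant of $\Sh^M_X$ in degree $\lambda$ is a product of factors $1-az^\alpha$, with $a\in\Bbbk^\times$ and $\alpha\in\N_0^\theta$ indivisible. If $n_\alpha(\lambda)$ is the number of factors with a given $\alpha$, counted with multiplicity, then
\[
\sum_\lambda n_\alpha(\lambda)\,t^\lambda=\ch X\cdot h_M\cdot\mu_\alpha(t^\alpha).
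\]
\end{proposition}

\begin{proof}
Set $B=\B(M)$. We may assume that $X$ has degree $0$. By \eqref{eq:Sh}, the matrix in degree $\lambda$ is a polynomial in $z$ with constant term $\id$ and invertible leading term $z^\lambda c^2(S_B\ot\id)$. So its determinant $\det_\lambda$ has constant term $1$ and leading exponent $\dim(B_\lambda\ot X)\lambda$.

Fix a prime divisor $W$ of $\operatorname{Spec}R$, with function field $F$. The group $\Gamma=\{\lambda\in\Lambda:z^\lambda|_W\in\Bbbk\}$ is saturated and has rank at most $1$.

On any Yetter--Drinfeld module define $\Theta(n)=S(n_{(-1)})\cdot n_{(0)}$. This map is natural and satisfies $\Theta(a\cdot n)=S^2(a)\cdot\Theta(n)$. It is invertible, with inverse $n\mapsto S^{-2}(n_{(-1)})\cdot n_{(0)}$.

Consider $F$-linear Yetter--Drinfeld modules $N$ over $B\#\tH$, with degrees in $\N_0^\theta$ and with $R$ acting through $F$. Call $N$ \emph{good} if:
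\begin{itemize}[leftmargin=*]
\item each $N_\lambda$ is a subquotient over $H$ of some $X'\ot F$, with $X'\in\YD{H}$ finite-dimensional;
\item all eigenvalues of $\Theta$ on each $N_\lambda$ lie in $\Bbbk$.
\end{itemize}
Subquotients of good modules are good. The module $\Ind_B(X\ot F)$ is good, because $S^2$ preserves $B_\lambda$ and $\Theta$ acts on $B_\lambda\ot X\ot F$ as $S^2\ot\Theta$.

Let $N\ne 0$ be good and let $N_\lambda\neq0$ have minimal height. The coaction on $N_\lambda$ takes values in $\tH\ot N_\lambda$. So $\Theta$ acts on it as $z^{-\lambda}$ times the corresponding map for $H$, whose eigenvalues lie in $\Bbbk^\times$. Hence $\lambda\in\Gamma$. As before, $\Ind_BN_\lambda$ is good.

Take all such $\lambda$ together. The kernel and cokernel of $\bigoplus_\lambda\Ind_BN_\lambda\to N$ are good and start at a greater height. Iterating,
\[
\ch N\in h_M\cdot\Z[[t^\lambda:\lambda\in\Gamma\cap\N_0^\theta]].
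\]

Localize $\Sh^M_X$ at $W$ and let $\varpi$ be a uniformizer. Let $J^i\subseteq\Ind_B(X\ot F)$ be the reduction of the preimage of $\varpi^i\Coind_B$. The $J^i$ are good, and the theory of elementary divisors gives
\[
\sum_\lambda\operatorname{ord}_W({\det}_\lambda)\,t^\lambda=\sum_{i\ge1}\ch J^i .
\]
If this series is not zero, then $\Gamma=\Z\alpha$ with $\alpha\in\N_0^\theta$ indivisible. In that case $W$ is defined by some $1-az^\alpha$, and the series is $h_M$ times a series in $t^\alpha$.

This proves the first claim, and shows that $\sum_\lambda n_\alpha(\lambda)t^\lambda=h_M\,e_\alpha(t^\alpha)$ for some series $e_\alpha$. Comparing leading exponents gives $\sum_\alpha n_\alpha(\lambda)\alpha=\dim(B_\lambda\ot X)\lambda$. In other words,
\[
\sum_\alpha e_\alpha(t^\alpha)\,\alpha=\dim X\sum_\alpha\mu_\alpha(t^\alpha)\,\alpha .
\]
Different $\alpha$ involve different monomials, so $e_\alpha=\dim X\cdot\mu_\alpha$.
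\end{proof}

\subsection{Reflections}

Assume that $R_iM$ is defined, and set $B_1=\B(M_i)$ and $B_1'=\B(M_i^*)$. By \eqref{eq:trans},
\begin{equation}\label{eq:first}
\Sh^M_X=\Psi\phi,\qquad\text{where}\quad \Psi=\Sh^K_{\Coind_{B_1}X_R},\quad\phi=\id_K\ot\Sh^{B_1}_{X_R}.
\end{equation}
If $B_1$ is finite-dimensional, then its top component $\omega$ is one-dimensional and generates $B_1$ as a $B_1$-comodule \cite[\S4.4]{HS2}.

\begin{lemma}\label{lem:Shrefl}
Assume that $\dim B_1<\infty$. After identifying graded $R$-modules along an isomorphism, we have
\[
\Sh^{R_iM}_{\omega\ot X}=\phi'\Psi,\qquad\text{where}\quad\phi'=\id_{\Omega(K)}\ot\Sh^{B_1'}_{(\omega\ot X)_R}.
\]
\end{lemma}

\begin{proof}
We may assume that $X$ is homogeneous. For degree reasons $B_1'$ coacts trivially on the component $\omega\ot X_R$ of $\Omega(\Coind_{B_1}X_R)$. By (R2) this component generates it as a $B_1'$-module. We obtain a surjective morphism
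\[
\Ind_{B_1'}(\omega\ot X)_R\to\Omega(\Coind_{B_1}X_R)
\]
between free $R$-modules of the same finite rank, hence an isomorphism. Now apply the second equality in \eqref{eq:trans} to $\Omega(K)\#B_1'$, and use that $\Omega$ preserves Shapovalov maps.
\end{proof}

\section{Rank 2}

In this section $\theta=2$ and $\gdim\B(M)<\infty$. We prove that $\varDelta$ is finite. For $n\ge2$, polynomial growth gives a constant $C$ such that
\begin{equation}\label{eq:mass}
\mathcal M(n):=\sum_{\alpha\in\varDelta\cap\N_0^2}\log h_\alpha(e^{-\hgt(\alpha)/n})=\log h_M(e^{-1/n},e^{-1/n})\le C\log n.
\end{equation}

\subsection{Real roots}

Reflect alternately at $1,2,1,\dots$ to obtain tuples $M^{(j)}$, $j\geq0$, with $M^{(0)}=M$. We write the entries of $M^{(j)}$ as $N_j$ and $N_{j-1}^*$, of degrees $r_j$ and $-r_{j-1}$, where $N_j$ is the entry to be reflected next. Thus
\[
r_{-1}=-\alpha_2,\quad r_0=\alpha_1,\quad r_{j+1}=m_jr_j-r_{j-1},\quad\det(r_{j-1},r_j)=1,
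\]
where $m_j$ is the largest $m$ with $(\ad_cN_j)^m(N_{j-1}^*)\ne0$. Set $d_j=\dim\B(N_j)\in[2,\infty]$, so that $m_j<d_j$. By (R1),
\begin{equation}\label{eq:string}
h_\sigma(s)\ge1+s\qquad\text{for }\sigma=ir_j-r_{j-1},\quad 0\le i\le m_j.
\end{equation}

Let $\mathcal C_j$ be the cone spanned by $r_j$ and $-r_{j-1}$. Since $\varDelta\subseteq\pm\mathcal C_j$, no root direction lies strictly between $r_{j-1}$ and $r_j$. So the $r_j$ turn counterclockwise without skipping any root direction. If $r_j=\alpha_2$ for some $j$, then $\varDelta$ is finite. \emph{For the rest of this section we assume that this does not happen}, and seek a contradiction.

Then all $r_j$ with $j\ge0$ lie in $\N_0^2$, and $m_j\ge1$. Their slopes increase to a limit $\vartheta\in(0,\infty]$. Every root direction in $\N_0^2$ of slope less than $\vartheta$ is one of the $r_j$.

\begin{lemma}\label{lem:noncentral}
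If $0\le l<k$, then $N_l^*$ does not centralize both $N_k$ and $N_{k+1}$.
\end{lemma}

\begin{proof}
The finite-dimensional objects centralized by $N_l^*$ are closed under tensor products, duals and subobjects. Since $N_{j+1}$ is a quotient of $N_j^{\ot m_j}\ot N_{j-1}^*$, the irreducible object $N_{j-1}^*$ embeds in $(N_j^{\ot m_j})^*\ot N_{j+1}$. So if $N_l^*$ centralized $N_k$ and $N_{k+1}$, it would centralize $N_{l+1}$, by descending induction. Then $m_{l+1}=0$, a contradiction.
\end{proof}

\subsection{A criterion for pairs of real roots}

We need a fact from commutative algebra.

\begin{lemma}\label{lem:coker}
Let $\beta,\gamma\in\Lambda$ be linearly independent, let $a,b\in\Bbbk^\times$, and set $I=(z^\beta-a,\,z^\gamma-b)\subseteq R$. Let $T$ be a square matrix over $R$ whose determinant is a unit times $\prod_i(1-a_iz^{\sigma_i})$. Assume that each $\sigma_i$ is indivisible and parallel to neither $\beta$ nor $\gamma$. Then
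\[
\dim(\coker T\ot_RR/I)\le\sum_i\min\big(|\det(\sigma_i,\beta)|,\,|\det(\sigma_i,\gamma)|\big).
\]
\end{lemma}

\begin{proof}
The module $Q=\coker T$ has a free resolution of length one over the two-dimensional regular ring $R$. So it has no non-zero submodule of finite length. Let $f=1-a_iz^{\sigma_i}$. The kernel of $f$ on $Q$ is torsion-free, hence free, over $R/(f)\simeq\Bbbk[w^{\pm1}]$. The quotient by this kernel is $fQ\subseteq Q$, which again has no submodule of finite length.

As $\det T$ annihilates $Q$, repeating this filters $Q$ by modules $R/(f)$. Localizing at $(f)$ shows that each occurs as often as $f$ divides $\det T$. Finally, $R/(f,z^\beta-a)$ has dimension $|\det(\sigma_i,\beta)|$, and likewise for $\gamma$.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $0\le l<k$ and $d\in\N$. Assume that $d_j<\infty$ for $l\le j\le k$, that $d_l,d_k\le d$, and that $N_l^*$ does not centralize $N_k$. Set
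\[
\beta=r_k,\qquad\gamma=-r_l,\qquad\xi_1=\frac1{4d^3},\qquad\xi_2=\frac1{16d^4},
\]
and write each $\alpha\in\Lambda$ as $x_1\beta+x_2\gamma$ with $x_1,x_2\in\mathbb Q$. Then
\[
\sum_{\alpha\in\varDelta\cap\mathcal C_k}\min(|x_1|,|x_2|)\;\mu_\alpha\big(\xi_1^{x_1}\xi_2^{x_2}\big)\ \ge\ \frac1{256\,d^8}.
\]
\end{proposition}

Note that $\beta$ and $\gamma$ contribute zero to this sum.

\begin{proof}
Set $h=h_{M^{(k)}}$, $D=\det(\beta,\gamma)>0$ and
\[
\mathcal E=\sum_{\alpha\in\varDelta\cap\mathcal C_k}\min(|x_1|,|x_2|)\,\mu_\alpha(t^\alpha).
\]
Write $M^{(k)}$ as in (R1), that is $\B(M^{(k)})=K\#B_1$ with $B_1=\B(N_k)$. In this proof $\Coind$ means $\Coind_{B_1}$. For a finite-dimensional graded $Y\in\YD{H}$ let $\Psi^Y=\Sh^K_{\Coind Y_R}$.

\begin{step}\label{step:factor}
There is a one-dimensional graded $\omega\in\YD{H}$, independent of $Y$, and a factorization $\Psi^Y=\sigma^Y\chi^Y\psi^Y$ with the following properties. First,
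\[
\chi^Y=\id_{K'}\ot\Sh^{\B(N_l^*)}_{(\omega\ot Y)_R},
\]
where $\kappa:=t^{\deg\omega}\ch K'$ satisfies $\kappa\cdot h_\gamma(t^\gamma)=h$. Second, $\det\sigma^Y\det\psi^Y$ is, up to a unit, the product of the factors of $\det\Sh_Y^{M^{(k)}}$ in the directions $\alpha\ne\beta,\gamma$.
\end{step}

Let $\omega_j$ be the top component of $\B(N_j)$. Define $Y_j$ for $l\le j\le k$ by $Y_k=Y$ and $Y_{j+1}\simeq\omega_j\ot Y_j$. Then $Y_{l+1}\simeq\omega\ot Y$ with $\omega$ as stated. Put $\Sh_j=\Sh^{M^{(j)}}_{Y_j}$. By \eqref{eq:first} and Lemma \ref{lem:Shrefl},
\[
\Sh_j=\Psi_j\phi_j,\qquad\Sh_{j+1}=\phi_j'\Psi_j .
\]
In each degree, $\det\phi_j$ and $\det\phi_j'$ are non-zero Laurent polynomials in $z^{r_j}$.

We claim that $\Psi_j=\phi_{j-1}'\cdots\phi_l'\,\psi_j$ for some $R$-linear map $\psi_j$. For $j=l$ take $\psi_l=\Psi_l$. If the claim holds for $j<k$, then
\[
(\phi_j'\cdots\phi_l')^{-1}\Psi_{j+1}=\psi_j\phi_{j+1}^{-1}
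\]
over the fraction field of $R$. The denominators on the two sides are coprime, because $r_{j+1}$ is not parallel to any of $r_l,\dots,r_j$. So this matrix has entries in $R$, and the claim holds for $j+1$.

Take $\sigma^Y=\phi'_{k-1}\cdots\phi'_{l+1}$, $\chi^Y=\phi_l'$ and $\psi^Y=\psi_k$. All these maps act on modules of graded rank $\ch Y\cdot h$, which gives the formula for $\kappa$. By \eqref{eq:Sh} in rank one, the degrees of $\det\phi_k$ in $z^\beta$ have generating series $\ch Y\cdot h\cdot\mu_\beta(t^\beta)$. Likewise those of $\det\chi^Y$ in $z^\gamma$ have generating series $\ch Y\cdot h\cdot\mu_\gamma(t^\gamma)$. By Proposition \ref{prop:det} they account for all the factors in the directions $\beta$ and $\gamma$.

\begin{step}
An exact functor on the curve $z^\beta=1$.
\end{step}

Let $\bar R=R/(z^\beta-1)$ and $u=z^\gamma$. Then $\bar R$ is a Laurent polynomial ring in one variable, and is free of rank $D$ over $\Bbbk[u^{\pm1}]$. A bar will denote reduction to $\bar R$.

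Since $z^\beta=1$ in $\bar R$, the object $\bar R$ centralizes $N_k$. So it is a Yetter--Drinfeld module over $B_1\#\tH$, with trivial action and coaction of $B_1$. Moreover $\Coind(Y\ot\bar R)\simeq(\Coind Y)\ot\bar R$. Let $P$ be a finite-dimensional Yetter--Drinfeld module over $B_1\#\tH$ on which $\Lambda$ acts trivially, and set
\[
\mathcal F(P)=\coker\Sh^K_{P\ot\bar R}.
\]

For $P=\Coind Y$ this Shapovalov map is $\bar\Psi^Y$. It is injective, because by Step \ref{step:factor} its determinant has no factor in the direction $\beta$. An irreducible $P$ embeds in $\Coind Y$, where $Y$ is its lowest component. So the map is injective for every $P$. Hence $\mathcal F$ is exact, and its values are finite-dimensional in each degree. Furthermore, $\mathcal F(\Coind Y)$ has a filtration with quotients
\begin{equation}\label{eq:filtration}
\coker\bar\psi^Y,\qquad\coker\bar\chi^Y,\qquad\coker\bar\sigma^Y .
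\end{equation}

\begin{step}
Estimates for the three cokernels.
\end{step}

On $\B^i(N_l^*)\ot\omega\ot Y$ the rank one Shapovalov map is a matrix over $\Bbbk[u]$. It equals $\id$ for $i=0$, and $\id-u\,c^2_{N_l^*,\omega\ot Y}$ for $i=1$. By Schur's lemma $c^2_{N_l^*,\omega}$ is a scalar $\zeta^{-1}$. Thus $c^2_{N_l^*,\omega\ot Y}$ is conjugate to $\zeta^{-1}c^2_{N_l^*,Y}$.

So, over $\Bbbk[u^{\pm1}]$, the cokernel for $i=1$ is killed by $u-\zeta$ when $Y=\Bbbk$. By hypothesis it is not killed by $u-\zeta$ when $Y=N_k$. In the latter case choose an eigenvalue $\zeta'\in\Bbbk^\times$ of $u$ on the image of $u-\zeta$.

For a finite-dimensional $\Bbbk[u]$-module $E$ define
\[
\mathsf g(E)=\dim E/(u-\zeta')E,\qquad\mathsf n(E)=\mathsf g\big((u-\zeta)E\big).
\]
Neither number increases on passing to a submodule or a quotient, and $\mathsf n\le\mathsf g$. For an exact sequence $0\to E'\to E\to E''\to0$ we have $\mathsf g(E)\le\mathsf g(E')+\mathsf g(E'')$ and
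\begin{equation}\label{eq:ng}
\mathsf n(E)\le\mathsf n(E')+\mathsf g(E''),\qquad\mathsf n(E)\le\mathsf g(E')+\mathsf n(E'').
\end{equation}
Indeed, $(u-\zeta)E/(u-\zeta)E'$ is a quotient of $E''$, and the kernel of $(u-\zeta)E\to(u-\zeta)E''$ lies in $E'$. For graded modules we apply $\mathsf g$ and $\mathsf n$ in each degree and form the generating series.

Write $h_\gamma(s)=\sum_ib_is^i$. Since $\bar R$ has rank $D$ over $\Bbbk[u^{\pm1}]$, the description above gives
\begin{equation}\label{eq:chi}
\begin{gathered}
\mathsf n(\coker\bar\chi^{N_k})\ge D\kappa\,t^{\beta+\gamma},\qquad
\mathsf n(\coker\bar\chi^{\Bbbk})\le D\kappa\sum_{i\ge2}b_it^{i\gamma},\\
\mathsf g(\coker\bar\chi^Y)\le D\kappa\cdot\ch Y\sum_{i\ge1}b_it^{i\gamma}.
\end{gathered}
\end{equation}
Now $|\det(\alpha,\gamma)|=D|x_1|$ and $|\det(\alpha,\beta)|=D|x_2|$. So Step \ref{step:factor}, Proposition \ref{prop:det} and Lemma \ref{lem:coker} give
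\begin{equation}\label{eq:error}
\mathsf g(\coker\bar\sigma^Y)+\mathsf g(\coker\bar\psi^Y)\le D\cdot\ch Y\cdot h\cdot\mathcal E.
\end{equation}

\begin{step}
Comparison of $Y=\Bbbk$ and $Y=N_k$.
\end{step}

In $\Coind\Bbbk=B_1$ the line $\Bbbk1$ is a subobject, and $B_1/\Bbbk1$ has lowest component $N_k$. Let $P$ be the image of the resulting morphism $B_1/\Bbbk1\to\Coind N_k$. Then $P$ is a subquotient of $\Coind\Bbbk$. The quotient $(\Coind N_k)/P$ has dimension at most $d^2$ and lives in degrees $i\beta$ with $i\ge2$.

Let $Y_1,\dots,Y_r$ now denote the lowest components of the composition factors of this quotient. By the exactness of $\mathcal F$ and \eqref{eq:ng},
\[
\mathsf n\big(\mathcal F(\Coind N_k)\big)\le\mathsf n\big(\mathcal F(\Coind\Bbbk)\big)+\sum_{a=1}^r\mathsf g\big(\mathcal F(\Coind Y_a)\big).
\]
Set $y=\sum_a\ch Y_a$. Using \eqref{eq:filtration}--\eqref{eq:error} and dividing by $D$, we obtain
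\[
\kappa\,t^{\beta+\gamma}\le\kappa\sum_{i\ge2}b_it^{i\gamma}+\kappa\,y\sum_{i\ge1}b_it^{i\gamma}+(1+y)\,\kappa\,h_\gamma(t^\gamma)\,\mathcal E .
\]

Evaluate at the positive point $t$ with $t^\beta=\xi_1$ and $t^\gamma=\xi_2$. The series $h$, and hence $\kappa\le h$, converges there. Indeed, on the cone spanned by $\beta$ and $\gamma$ we have $t^\alpha\le e^{-|\hgt(\alpha)|/n}$ for some $n$, so \eqref{eq:mass} applies. The other root directions in $\mathcal C_k$ are the $-r_j$ with $l<j<k$, and these contribute polynomials.

At this point $y\le d^2\xi_1^2\le1$ and $h_\gamma\le d$. Dividing by $\kappa$ gives
\[
\xi_1\xi_2\le d\,\xi_2^2+d^3\xi_1^2\xi_2+2d\,\mathcal E=\tfrac12\xi_1\xi_2+2d\,\mathcal E .
\]
Hence $\mathcal E\ge\xi_1\xi_2/4d=1/(256d^8)$.
\end{proof}

\subsection{On the limit slope}

To apply the criterion we need many real roots with $d_j$ bounded and with heights that grow geometrically.

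\begin{lemma}\label{lem:cf}
The slope $\vartheta$ is irrational. Let $\vartheta=[a_0;a_1,\dots]$ be its continued fraction, and set
\[
w_{-2}=\alpha_1,\qquad w_{-1}=\alpha_2,\qquad w_n=a_nw_{n-1}+w_{n-2}.
\]
Then each $w_{2i}$ is one of the $r_j$, and $\log\hgt(w_n)=O(n)$.
\end{lemma}

\begin{proof}
Consider pairs $(v,w)$ in $\N_0^2$ with $\det(v,w)=1$, where $v$ is some $r_j$ and $w$ has slope at least $\vartheta$. The pair $(\alpha_1,\alpha_2)$ is of this kind. For any such pair, $w=ir_j-r_{j-1}$ with
\[
i=\det(r_{j-1},w)\ge0,\qquad m_j-i=\det(r_{j+1},w)>0 .
\]
So $h_{v+w}(s)\ge1+s$ by \eqref{eq:string}. If $v+w$ has slope less than $\vartheta$, it is some $r_{j'}$, and we pass to $(v+w,w)$. Otherwise we pass to $(v,v+w)$.

This is the Stern--Brocot algorithm for $\vartheta$, and all its mediants $\sigma$ satisfy $h_\sigma(s)\geq1+s$. By \eqref{eq:mass}, only $O(\log n)$ of them have height at most $n$. If $\vartheta$ were rational or infinite, their heights would eventually form an arithmetic progression. So $\vartheta$ is irrational.

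The $w_{2i}$ occur as first entries of our pairs, so they are among the $r_j$. There are $a_0+\dots+a_n$ mediants up to $w_n$, and $\hgt(w_n)\le\prod_{i\le n}(a_i+1)$. Hence, for a constant $C'$,
\[
\sum_{i\le n}a_i\le C'+C'\sum_{i\le n}\log(a_i+1).
\]
Since $C'\log(a+1)\le a/2+O(1)$, both sums are $O(n)$.
\end{proof}

Let $\eta$ be the linear form with $\eta(\alpha_1)=\vartheta/(1+\vartheta)$ and $\eta(\alpha_2)=-1/(1+\vartheta)$. Then
\begin{equation}\label{eq:deteta}
\det(v,w)=\eta(v)\hgt(w)-\hgt(v)\eta(w).
\end{equation}
The numbers $\eta(r_j)/\hgt(r_j)$ are positive and decrease with $j$. For $i\ge1$ write
\[
v_i=w_{2i}=r_{j_i},\qquad T_i=\hgt(v_i),\qquad\epsilon_i=\eta(v_i),\qquad\Pi_i=\prod_{j_i\le j<j_{i+1}}d_j .
\]
The recursion for the $w_n$ gives
\begin{equation}\label{eq:geom}
T_{i+1}\ge2T_i,\qquad\epsilon_{i+1}\le\epsilon_i/2 .
\end{equation}
Since $\hgt(r_{j+1})\le d_j\hgt(r_j)$ for $j\ge1$, we also have
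\begin{equation}\label{eq:segment}
\hgt(r_j)\le T_i\prod_{j_i\le j'<j}d_{j'},\qquad\eta(r_j)\le\epsilon_i\prod_{j_i\le j'<j}d_{j'}\qquad(j\ge j_i).
\end{equation}

\begin{lemma}\label{lem:average}
Set $\lambda_i=\log_2\Pi_i\in[1,\infty]$. There is $C_1\geq1$ such that
\[
\sum_{i=1}^L\min(\lambda_i,L)\le C_1L\qquad\text{for all }L\ge1 .
\]
\end{lemma}

\begin{proof}
The algebra $\B(N_j)$ is generated in degree one, so it has no gaps in its grading. Hence $h_{r_j}(s)\ge\sum_{0\le a<d_j}s^a$ for real $0<s<1$. Use \eqref{eq:segment} and expand integers in the mixed radix $d_{j_i},d_{j_i+1},\dots$, stopping at an infinite $d_j$ if there is one. This gives
\[
\prod_{j_i\le j<j_{i+1}}h_{r_j}(e^{-\hgt(r_j)/n})\ge\sum_{0\le a<\Pi_i}e^{-aT_i/n}\ge e^{-1}\min(\Pi_i,n/T_i).
\]
Take $n=2^LT_L$ and multiply over $i\le L$. The claim follows from \eqref{eq:mass}, because $\log T_L=O(L)$ by Lemma \ref{lem:cf}.
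\end{proof}

\subsection{Proof of the theorem in rank 2}

\begin{theorem}\label{thm:rank2}
If $\theta=2$ and $\gdim\B(M)<\infty$, then $\varDelta$ is finite.
\end{theorem}

\begin{proof}
We keep the assumption and notation above. Fix integers $\lambda_*\ge15C_1$ and $J\ge160C_1$, and set $d=2^{\lambda_*}$. Let $W_0\geq\lambda_*$ be a large integer, and let $L=30\cdot2^JW_0$.

For an integer $W$ consider the pairs $(p,q)$ with $1\le p<q<L$ and $W\le q-p<2W$. Call such a pair \emph{admissible} if
\[
\lambda_p,\lambda_q,\lambda_{q+1}\le\lambda_*\qquad\text{and}\qquad\lambda_i\le W/8\quad\text{for all }p\le i\le q.
\]

\begin{stepb}
For some $W\in\{W_0,2W_0,\dots,2^{J-1}W_0\}$ there are at least $LW/2$ admissible pairs.
\end{stepb}

Let $\nu(W)$ be the number of $i\le L$ with $\lambda_i>W/8$. Summing over the $J$ values of $W$ and using Lemma \ref{lem:average},
\[
\sum_WW\nu(W)\le\sum_{i\le L}2\min(8\lambda_i,L)\le16C_1L .
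\]
Choose $W$ with $W\nu(W)\le16C_1L/J$. There are at least $(L-2W)W\ge9LW/10$ pairs in all. The first condition fails for at most $3W\cdot C_1L/\lambda_*\le LW/5$ of them. The second fails for at most $2W^2\nu(W)\le LW/5$ of them. This proves the step.

\medskip

We take $W_0$ so large that $\delta:=d\,2^{-W}$ satisfies $\delta\le\min(1/2,1/W)$.

Fix an admissible pair $(p,q)$ and let $l=j_p$. By Lemma \ref{lem:noncentral}, $N_l^*$ does not centralize $N_k$ for some $k\in\{j_q,j_q+1\}$. Proposition \ref{prop:criterion} then applies, with $\gamma=-v_p$ and $\beta=r_k$.

The root $\beta$ is either $v_q$ or lies strictly between $w_{2q}$ and $w_{2q+1}$, which form a basis of $\Lambda$. Hence $\hgt(\beta)\ge T_q$. Together with \eqref{eq:deteta}--\eqref{eq:segment}, this gives
\begin{equation}\label{eq:beta}
T_q\le\hgt(\beta)\le dT_q,\qquad\eta(\beta)\le\delta\epsilon_p,\qquad D=\det(v_p,\beta)\ge\tfrac12\epsilon_p\hgt(\beta).
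\end{equation}
Split the sum in Proposition \ref{prop:criterion} as $\mathcal E_{\rm out}(p,q)+\mathcal E_{\rm in}(p,q)$. The first part is over $\alpha=-r_j$ with $l<j<k$. The second is over the $\alpha$ with $x_1,x_2>0$.

\begin{stepb}
$\mathcal E_{\rm out}(p,q)\le4W\,2^{-W/4}$.
\end{stepb}

Let $\alpha=-r_j$ with $j_i\le j<j_{i+1}$, where $p\le i\le q$. By \eqref{eq:deteta}--\eqref{eq:beta},
\[
|x_1|=\frac{\det(v_p,r_j)}D\le\frac{2\hgt(r_j)}{T_q}\le2\Pi_i2^{i-q},\qquad
|x_2|=\frac{\det(r_j,\beta)}D\le\frac{2\eta(r_j)}{\epsilon_p}\le2\Pi_i2^{p-i}.
\]
So $\min(|x_1|,|x_2|)\le2\Pi_i2^{-W/2}$. As $h_\alpha$ is a polynomial of degree less than $d_j$, we have $\mu_\alpha\le d_j$ on all positive reals. The $d_j$ belonging to a given $i$ add up to at most $\Pi_i\le2^{W/8}$. There are at most $2W$ values of $i$, and the bound follows.

\begin{stepb}
The sum of $\mathcal E_{\rm in}(p,q)$ over all admissible pairs is at most $C_2L$, where $C_2$ does not depend on $W_0$.
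\end{stepb}

For $\alpha\in\varDelta$ define
\[
A_q=|\hgt(\alpha)|/T_q,\qquad E_p=|\eta(\alpha)|/\epsilon_p,\qquad F_\alpha(\tau)=\mu_\alpha(e^{-\tau}).
\]
These do not change when $\alpha$ is replaced by $-\alpha$. The function $F_\alpha$ is non-increasing, and $\int_\tau^\infty F_\alpha=\log h_\alpha(e^{-\tau})$.

Let $\alpha=x_1\beta-x_2v_p$ with $x_1,x_2>0$, and put $x_*=\max(x_1,x_2)$. Apply $\hgt$ and $\eta$ to this equality and use \eqref{eq:geom} and \eqref{eq:beta}. We get
\[
x_1\le A_q+\delta x_2,\qquad x_2\le E_p+\delta x_1,\qquad\max(A_q,E_p)\le d\,x_* .
\]
In particular $x_*\le2\max(A_q,E_p)$. Since $\xi_1^{x_1}\xi_2^{x_2}\le e^{-x_*}$, the contribution of $\alpha$ to $\mathcal E_{\rm in}(p,q)$ is at most
\begin{equation}\label{eq:term}
\big(\min(A_q,E_p)+2\delta\max(A_q,E_p)\big)\,F_\alpha\big(\max(A_q,E_p)/d\big).
\end{equation}

Fix $\pm\alpha$ and sum \eqref{eq:term} over all pairs. By \eqref{eq:geom}, $A_{q+1}\le A_q/2$ and $E_{p+1}\ge2E_p$. Consider first the pairs with $E_p\le A_q$. For a fixed $q$ they contribute at most
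\[
(2+2\delta W)A_qF_\alpha(A_q/d)\le8d\int_{A_q/2d}^{A_q/d}F_\alpha .
\]
These intervals do not overlap as $q$ varies, so the total is at most $8d\int_{A_L/2d}^\infty F_\alpha$.

The pairs with $A_q<E_p$ are treated in the same way, fixing $p$ and noting that $E_p>A_L$. Altogether $\pm\alpha$ contributes at most $16d\log h_\alpha(e^{-A_L/2d})$. Summing over $\pm\alpha$ gives $16d\,\mathcal M(2dT_L)$. This is at most $C_2L$, by \eqref{eq:mass} and Lemma \ref{lem:cf}.

\medskip

Proposition \ref{prop:criterion} and the three steps now give
\[
\frac{LW}2\Big(\frac1{256\,d^8}-4W\,2^{-W/4}\Big)\le C_2L
\]
whenever the bracket is positive. The constants $d$ and $C_2$ do not depend on $W_0$, and $W\ge W_0$. For large $W_0$ this is a contradiction.
\end{proof}

\section{Rank greater than 2}\label{sec:higher}

\begin{theorem}\label{thm:all}
For any $H$ and any $\theta$, if $\gdim\B(M)<\infty$, then $\varDelta$ is finite.
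\end{theorem}

\begin{proof}
We argue by induction on $\theta$, for all $H$ at once. The case $\theta=1$ is trivial and $\theta=2$ is Theorem \ref{thm:rank2}.

Let $\theta\ge3$ and fix $i$. By Lemma \ref{lem:reflections} and (R1), $(L_j)_{j\ne i}$ is a tuple of $\theta-1$ finite-dimensional irreducible Yetter--Drinfeld modules over $\B(M_i)\#H$. This Hopf algebra has bijective antipode. The Nichols algebra $K$ of the tuple is a subalgebra of $\B(M)$, so it has finite $\gdim$. By induction it has finitely many root directions in $\Lambda/\Z\alpha_i$.

By \eqref{eq:hrefl}, the Hilbert series of $K$ for this grading is $\prod_{\alpha\ne\alpha_i}h_\alpha(t^{\bar\alpha})$, where $\bar\alpha$ is the class of $\alpha$. By Lemma \ref{lem:positive} no cancellation occurs in this product. So for every $\alpha\in\varDelta\setminus\{\pm\alpha_i\}$, the vector $\bar\alpha$ is parallel to a root direction of $K$. Thus $\varDelta$ is covered by finitely many planes containing $\alpha_i$.

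Apply this for $i=1,2,3$. Three planes containing $\alpha_1$, $\alpha_2$ and $\alpha_3$ respectively cannot all coincide, so they meet in at most a line. Hence $\varDelta$ lies in finitely many lines, and is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume that $\gdim\B(M)<\infty$. By Lemma \ref{lem:reflections}, $M$ admits all reflections. The real roots belong to $\varDelta$, so (i) follows from Theorem \ref{thm:all}. Given (i), the factorization in (R3) shows that $\B(M)$ has polynomial growth if and only if every $\B(M_\beta)$ does.
\end{proof}

\section{Some consequences}

The Nichols algebra of a one-dimensional braided vector space has $\gdim$ at most $1$. So condition (ii) is automatic for diagonal braidings.

\begin{corollary}
Conjecture \ref{conj} and its converse hold in every characteristic.
\end{corollary}

Next let $G$ be a non-abelian group and let $M$ be a tuple of $\theta\ge2$ finite-dimensional irreducible objects of $\YD{\Bbbk G}$. Assume that their supports generate $G$. Assume also that $M$ is braid-indecomposable, that is, it cannot be split into two non-empty subtuples that centralize each other.

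By the main theorems of \cite{HV1} ($\theta=2$) and \cite{HV2} ($\theta\ge3$), such a tuple admits all reflections and has a finite Weyl groupoid exactly when $\dim\B(M)<\infty$. These tuples are listed there.

\begin{corollary}
For such $M$, we have $\gdim\B(M)<\infty$ if and only if $\dim\B(M)<\infty$.
\end{corollary}

Finally, the theorem restricts modules that are not semisimple, and Hopf algebras whose coradical is a Hopf subalgebra.

\begin{corollary}
Let $V\in\YD{H}$ be finite-dimensional, and let $M$ be the tuple of its composition factors. Then $M$ admits all reflections and has a finite Weyl groupoid in each of the following cases:
\begin{enumerate}[label=\rm(\alph*)]
\item $\gdim\B(V)<\infty$;
\item $H$ is the coradical of a Hopf algebra $A$ with $\gdim A<\infty$, and $V$ is contained in the infinitesimal braiding of $A$.
\end{enumerate}
\end{corollary}

\begin{proof}
A composition series of $V$ filters $V^{\ot n}$. The quantum symmetrizer of $\bigoplus_iM_i$ is the associated graded map of that of $V$. Hence $\dim\B^n(M)\le\dim\B^n(V)$, and (a) follows from Theorem \ref{thm:main}. In case (b), $\B(V)$ is a subalgebra of $\operatorname{gr}A$, and $\gdim\operatorname{gr}A\le\gdim A$ by \cite[Lemma 6.5]{KL}. So (a) applies.
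\end{proof}

\end{document}
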